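# A Global Quotient Theorem for Orbifolds and Orbispaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** An effective orbifold is the quotient of its frame bundle by an orthogonal group. This reduces its homotopy theory to that of a Borel space. Non-effective orbifolds, such as twisted sectors, are not presented by their frame bundles. Pardon proved that they are still quotients of manifolds by compact Lie groups, provided that the orders of their isotropy groups are bounded.

We remove this hypothesis: every connected orbifold is the quotient of a manifold by a unitary group. We also allow compact Lie isotropy groups. Such an orbispace, if compact or if smooth and connected, is a global quotient exactly when it has a vector bundle on which its isotropy groups act with finite kernels. Applications are given to homotopy groups, free loop spaces and twisted vector bundles.

## 1 Introduction

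In [C1], Chen defined the homotopy groups of an orbispace through its loop space. Parts 6 and 7 of his Theorem A compute them by the Borel construction in two cases: for the quotient of a single $G$-space, and for an orbifold presented by its frame bundle (Theorem 4.2.7 there). The second case requires the orbifold to be effective, although the twisted sectors which motivate the theory usually are not [C1, Remark 3.5.6]. Every topological stack is now known to have a classifying space [N]. That construction, however, does not provide a compact group acting on a manifold.

Whether every orbifold has such a presentation is an old question; see [HM] and [ALR, Conjecture 1.55]. Partial answers were given by Henriques and Metzler [HM] and by Lück and Oliver [LO]. The strongest previous result is due to Pardon [Pa], who gave a positive answer when the isotropy groups have bounded order, and hence for all compact orbifolds. Becerra and Lupercio [BL1, BL2] have since obtained explicit ranks under the same hypothesis. The works [LO, Pa, BL1, BL2] construct vector bundles whose fibres are multiples of the regular representations. Without a bound on the orders, no such bundle exists.

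We write $G_x$ for the isotropy group of a point $x$. For a complex vector bundle $V$, we write $K_x$ for the kernel of the action of $G_x$ on $V_x$. We call $V$ *faithful* if every $K_x$ is trivial, and *almost faithful* if every $K_x$ is finite. Orbifolds need not be effective or compact. A *Lie orbispace* is allowed to have compact Lie isotropy groups; precise conventions are in section 2.1.

**Theorem A:**

1. *Every connected orbifold $X$ is a quotient $[Y/\mathrm U(N)]$ of a smooth manifold $Y$. The integer $N$ depends only on $\dim X$ and on the order of the generic isotropy group.*
2. *For all $k\ge1$, $\pi_k(X)$ is isomorphic to the $k$-th homotopy group of the Borel space of $(Y,\mathrm U(N))$.*
3. *Let $X$ be a Lie orbispace which is either compact, or smooth and connected. Then $X=[Y/\mathrm U(N)]$ for some $N$ and some space $Y$ if and only if $X$ has an almost faithful vector bundle $V$. In the smooth case $Y$ is a manifold, and $N$ is bounded in terms of $\dim X$, the rank of $V$, and the order of any one $K_x$.*

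Chen's Theorem B provides local charts for the free loop space $\mathcal LX$ of an orbifold. Theorem A replaces them by one global chart.

**Theorem B:** *The free loop space of a connected orbifold is the quotient of a pre-Hilbert manifold $\mathcal P$ by an action of $\mathrm U(N)$ with finite stabilizers. Rotation of loops lifts to a flow on $\mathcal P$ commuting with $\mathrm U(N)$. The quotient of the fixed-point set of this flow is the space $\widetilde X$ of all sectors of $X$.*

Tu, Xu and Laurent-Gengoux conjectured that every torsion $S^1$-gerbe over a proper Lie groupoid with compact orbit space admits a twisted vector bundle [TXL, Conjecture 5.7]. We prove this for all actions of compact Lie groups, even on non-compact manifolds. For general proper Lie groupoids it fails (Example 5.3.3).

**Theorem C:** *Let a compact Lie group $G$ act smoothly on a manifold $Y$. Every class $\alpha\in H^3_G(Y;\mathbb Z)$ with $m\alpha=0$, $m\geq 1$, admits an $\alpha$-twisted equivariant vector bundle of finite positive rank. The rank is bounded in terms of $G$, $\dim Y$ and $m$.*

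The paper is organized as follows. Section 2 constructs compact orbispaces which classify transition data, in the manner of Milnor's join construction [Mi].

Section 3 treats the compact case. We pass to a flag bundle and extract roots of finitely many sections. A power map then produces a quotient with finite isotropy, to which Pardon's theorem applies. The resulting bundle is brought back down by Toeplitz operators. The root construction is that of [Ca, AGV], and its use here was suggested by the covering trick of Bloch and Gieseker [BG]. Flag bundles and finite universal complexes also occur, for a different purpose, in [Pa].

Section 4 reduces the non-compact smooth case to the compact one, by enlarging every isotropy group to a compact Lie group from a finite list. Thus groups of positive dimension are needed even for part 1 of Theorem A. Section 5 contains the applications, and examples showing that the hypotheses cannot be dropped.

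## 2 Compact Models of Orbispaces

### 2.1 Lie orbispaces

Following [Pa], a *Lie orbispace* is a topological stack $X$ covered by open substacks $[U/G]$ with $G$ a compact Lie group. We require $U$ to be locally compact Hausdorff, and the coarse space $X_{top}$ to be paracompact Hausdorff. The words compact and connected refer to $X_{top}$.

We call $X$ *smooth* if it is a differentiable stack whose charts can be taken to be balls $U$ in representations of the groups $G_x$, the *slice representations*. Then $\dim X=\dim U-\dim G_x$. Every proper Lie groupoid gives an example [Zu]. An orbifold is a smooth Lie orbispace with finite isotropy groups. Vector bundles are complex and Hermitian, of constant finite rank.

We use three standard facts. General references for compact group actions are [Br, Se].

(a) By the slice theorem, every $x$ has a chart $[U/G_x]$ in which $G_x$ fixes a point over $x$. After shrinking $U$, each of finitely many given bundles $V$ is equivariantly isometric to $U\times V_x$. We call such a chart *centered*.

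(b) A principal $G$-bundle $W\to X$ determines homomorphisms $G_x\to G$, up to conjugacy. Their images are the stabilizers of the $G$-space $W_{top}$. If they are all injective, then $W$ is a space and $X=[W/G]$. Taking frames, we see that $X$ is a quotient by $\mathrm U(N)$ if and only if it has a faithful bundle of rank $N$. If $X$ and the bundle are smooth, the frames form a manifold.

(c) Over a smooth $X$, every continuous vector bundle has a smooth structure. The argument is that of [Pa, proof of Corollary 1.3] and [BL1, §4], with Haar measure in place of finite sums. Centered charts give local smooth structures. Given two, over open sets $A$ and $A'$, approximate the identity over $A\cap A'$ by a smooth isomorphism between them, with error tending to zero at the frontier of $A$ in $A'$. This defines a continuous automorphism over $A'$ which makes the second structure agree with the first. Now induct over a countable cover of each component.

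The one deep result that we quote is the following special case of [Pa, Theorem 1.1].

**Theorem 2.1.1 (Pardon):** *A compact Lie orbispace with finite isotropy groups has a faithful vector bundle.*

An elementary lemma will be used twice.

**Lemma 2.1.2:** *Let $\Lambda$ be a group with a normal subgroup $K\supset[\Lambda,\Lambda]$ of order at most $m$, and put $r=(m^2)!$. Then $x\mapsto x^r$ is a homomorphism from $\Lambda$ to its center, and it is trivial on $K$.*

**Proof:** The conjugates of $x$ lie in $xK$, so the centralizer of $x$ has index at most $m$. Hence the center of a two-generator subgroup $\langle x,y\rangle$ has index $j\le m^2$ in that subgroup. The transfer to this center is the map $g\mapsto g^j$, and $j$ divides $r$. Therefore $(xy)^r=x^ry^r$, and $x^r$ commutes with $y$. Finally $|K|$ divides $r$. $\Box$

### 2.2 Patterns and their classifying orbispaces

**Lemma 2.2.1:** *Let $W\to X$ be a principal bundle with compact Lie structure group $G$, and let $C\subset X_{top}$. Let $\mathcal H$ be a non-empty family of closed subgroups of $G$, such that for each $x\in C$ the image of $G_x$ is conjugate into a member of $\mathcal H$. Assume that either*

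- *$C$ is compact, or*
- *$\mathcal H$ is finite and $C$ is metrizable of covering dimension at most $d$.*

*Then $W|_C$ maps equivariantly to a non-empty compact invariant subset $Z$ of a representation of $G$, all of whose stabilizers are conjugate into members of $\mathcal H$. In the second case $Z$ depends only on $G$, $\mathcal H$ and $d$.*

**Proof:** By the slice theorem, $C$ is covered by open sets over each of which $W_{top}$ maps equivariantly to some $G/H$ with $H\in\mathcal H$. In the first case, take a finite subcover. In the second, refine the cover to a union of $d+1$ families of pairwise disjoint open sets. Within each family, merge the sets which use the same $H$. This leaves $(d+1)|\mathcal H|$ open sets.

A partition of unity combines the local maps into a map to the join $Z$ of the corresponding orbits $G/H$. Each orbit embeds in a representation, and $Z$ embeds in the direct sum of these. $\Box$

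We call a closed subgroup of $G\times G'$ a *graph* if it meets both factors trivially. If $\mathcal H$ consists of graphs, then both factors act freely on $Z$.

**Definition 2.2.2:** *A pattern consists of a finite set $I$, compact Lie groups $G_a$ for $a\in I$, and spaces $Z_{ab}$ indexed by the two-element subsets of $I$. Each $Z_{ab}$ is a non-empty compact invariant subset of a representation of $G_a\times G_b$, on which both factors act freely.*

*The classifying stack $B$ of the pattern assigns to a space $S$ the groupoid of the following data:*

- *continuous functions $\rho_a\ge0$ on $S$ with $\sum\rho_a=1$;*
- *principal $G_a$-bundles $W_a$ over $\{\rho_a>0\}$;*
- *equivariant maps $W_a\times_SW_b\to Z_{ab}$ over $\{\rho_a\rho_b>0\}$.*

No cocycle condition is imposed. For $J\subset I$ we write
$$\rho_J=\prod_{a\in J}\rho_a,\qquad G_J=\prod_{a\in J}G_a,\qquad Z_J=\prod_{\{a,b\}\subset J}Z_{ab}.$$

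**Lemma 2.2.3:** *The stack $B$ is a compact Lie orbispace. At a point where $\rho_a>0$, its isotropy group embeds in $G_a$ by acting on $W_a$.*

**Proof:** Fix $a$. For $J\ni a$, the group $G_{J\setminus a}$ acts freely on $Z_J$, because each $G_b$ acts freely on $Z_{ab}$. Let $Q_J$ be the quotient, a compact metrizable space.

Consider objects over $S$ for which $\rho_a>0$ everywhere and $W_a$ is trivialized. Over $\{\rho_J>0\}$, the remaining data indexed by $J$ are a principal $G_{J\setminus a}$-bundle with an equivariant map to $Z_J$. This is the same as a map $q_J$ to $Q_J$. So such an object amounts to $\rho$ together with maps $q_J$ compatible with the projections $Q_J\to Q_{J'}$, for $a\in J'\subset J$.

Regard $q_J$ as a map from all of $S$ to the cone on $Q_J$, with radial coordinate $\rho_J$. Since $Q_J$ is compact, continuity at the vertex is automatic. The objects under consideration are therefore represented by a closed subspace
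$$U_a\subset\{\rho:\rho_a>0\}\times\prod_{J\ni a}\mathrm{Cone}(Q_J).$$
Thus the open substack $\{\rho_a>0\}$ of $B$ is $[U_a/G_a]$, with $U_a$ locally compact Hausdorff.

Two points of $B_{top}$ either have different values of $\rho$ or lie in a common chart, so $B_{top}$ is Hausdorff. It is covered by the compact sets $\{\rho_a\ge1/|I|\}$. $\Box$

**Corollary 2.2.4:** *Let $X$ be compact, with a finite open cover $\{X_a\}$ and principal $G_a$-bundles $W_a\to X_a$. Suppose that the kernel of $G_x\to G_a$ is the same for all $a$ with $x\in X_a$. Then there are a pattern with groups $G_a$ and a morphism $X\to B$ which has this kernel on each $G_x$.*

**Proof:** Choose a partition of unity with $\operatorname{supp}\rho_a\subset X_a$. The image of each $G_x$ in $G_a\times G_b$ is a graph. Apply Lemma 2.2.1 to $W_a\times_XW_b$ over $\operatorname{supp}\rho_a\cap\operatorname{supp}\rho_b$. The statement about kernels follows from Lemma 2.2.3. $\Box$

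We next incorporate a vector bundle. Suppose that a pattern is given together with homomorphisms $p_a:G_a\to\mathrm U(n)$ having finite kernels. Replace $Z_{ab}$ by $Z_{ab}\times\mathrm U(n)$, where $(g,h)$ acts on the new coordinate by
$$u_{ab}\mapsto p_a(g)\,u_{ab}\,p_b(h)^{-1},\qquad u_{ba}=u_{ab}^{-1}.$$
In the classifying orbispace of this new pattern, let $B'$ be the closed substack on which $u_{ab}u_{bc}=u_{ac}$ whenever $\rho_a\rho_b\rho_c>0$. Over $B'$ the bundles $W_a\times_{G_a}\mathbb C^n$ glue to an almost faithful bundle $\mathcal V$.

Suppose that $X\to B$ is a morphism and $V$ is a bundle on $X$ identified with $W_a\times_{G_a}\mathbb C^n$ over each $\{\rho_a>0\}$. Then the transition functions of $V$ lift the morphism to $X\to B'$.

**Lemma 2.2.5:** *The frame bundle $P$ of $\mathcal V$ has the following property.*

(E) *$P_{top}$ embeds equivariantly in a finite-dimensional representation of $\mathrm U(n)$.*

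**Proof:** Take a frame at a point with $\rho_J>0$, and express it in each of the trivializations indexed by $J$. This determines a point of
$$(Z_J\times\mathrm U(n)^J)/G_J,$$
on which $\mathrm U(n)$ acts by right multiplication. The $G_J$-invariant polynomials of degree at most some fixed number separate the $G_J$-orbits, and they form a finite-dimensional representation of $\mathrm U(n)$. Evaluation embeds the quotient in the dual representation. Let $h_J$ be the resulting bounded equivariant map on $\{\rho_J>0\}\subset P_{top}$.

The map $(\rho,(\rho_Jh_J)_J)$ is continuous on the compact space $P_{top}$. It is injective, since a point is determined by $\rho$ and by $h_J$ for $J=\{a:\rho_a>0\}$. $\Box$

## 3 Faithful Bundles over Compact Orbispaces

### 3.1 Root orbispaces

Let $L$ be a line bundle with a section $s$ over a compact Lie orbispace $F$. The $r$-th *root orbispace* $F'\to F$ parametrizes points of $F$ together with a Hermitian line $M$, an isometry $M^r\cong L$, and a vector $w\in M$ with $w^r=s$.

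Over a chart $[U/\Gamma]$ in which $L$ is given by a character $\chi$, it is $[U'/\Gamma']$, where
$$U'=\{(u,w)\in U\times\mathbb C: w^r=s(u)\},\qquad \Gamma'=\{(\gamma,t)\in\Gamma\times\mathrm U(1):t^r=\chi(\gamma)\}. \tag{3.1.1}$$
The action is $(\gamma,t)(u,w)=(\gamma u,tw)$. The roots of unity $\mu_r\subset\Gamma'$ are central, and $U'/\mu_r=U$. So $F'$ has the same coarse space as $F$, and $F'\to F$ is an isomorphism where $s\ne0$.

The following is a topological form of the passage from an orbifold bundle to the underlying bundle of a parabolic bundle [Bi].

**Lemma 3.1.1:** *For each vector bundle $E'$ on $F'$ there is a vector bundle $E$ on $F$ with the following property. If $x'\in F'$ lies over $x$, and $K\subset G_{x'}$ acts trivially on $M$, then $K$ embeds in $G_x$ and $E_x\cong E'_{x'}$ as representations of $K$.*

**Proof:** Over $D=\{s=0\}$ the group $\mu_r$ acts on the fibres of $E'$. Take the self-adjoint endomorphism of $E'|_D$ which equals $j$ on the summand of weight $j$, for $0\le j<r$. Extend it to a self-adjoint endomorphism of $E'$ by the Tietze theorem, averaging and a partition of unity.

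Over a neighborhood $O$ of $D$, its spectrum lies within $1/3$ of $\{0,\dots,r-1\}$. Spectral projections then give a splitting $E'|_O=\bigoplus E_j$ which extends the weight decomposition.

The stabilizers of $\mu_r$ are non-trivial only over $D$, and they act trivially on $E_j\otimes M^{-j}$. Hence $\bigoplus E_j\otimes M^{-j}$ descends to $F|_O$. Off $D$, the section $w/|w|$ trivializes $M$ and identifies this bundle with $E'$. Gluing it to $E'|_{F\setminus D}$ gives $E$. The stated property is clear from (3.1.1) and the construction. $\Box$

### 3.2 The flag bundle

In sections 3.2 and 3.3, until Theorem 3.3.2, $X$ is compact and $V$ is an almost faithful bundle of rank $n$ whose frame bundle $P$ satisfies (E).

In a centered chart at $x$, all the kernels are subgroups of $K_x$. So by compactness their orders are bounded by some $m$. Put $r=(m^2)!$.

Let $T\subset\mathrm U(n)$ be the diagonal torus, and let $F=[P/T]$ be the bundle of complete flags of $V$. For $y\in F$ over $x$, the action on the $n$ tautological lines is a homomorphism $G_y\to T$. Its kernel is $K_x$, which we also denote by $K_y$.

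**Proposition 3.2.1:** *There is a vector bundle $E$ on $F$ such that $K_y$ acts faithfully on $E_y$ for every $y$.*

**Proof:** Complexify the representation in (E), restrict it to $T$, and diagonalize. The coordinates of the embedding become sections $s_i$ of line bundles $L_i$ on $F$, associated with characters $\chi_i$ of $T$. Add the $n$ tautological line bundles to this list, with zero sections, and let $l$ be its length.

The stabilizer in $T$ of a point of $P_{top}$ over $y$ is the image of $G_y$. Since we have an embedding, this gives
$$\operatorname{im}(G_y\to T)=\{t\in T:\chi_i(t)=1\text{ whenever }s_i(y)\ne0\}. \tag{3.2.1}$$
We also write $\chi_i$ for the resulting characters of $G_y$, and put $\chi=(\chi_1,\dots,\chi_l)$. The kernel of $\chi$ on $G_y$ is $K_y$.

Let $F'$ be obtained by taking the $r$-th root of each $(L_i,s_i)$ in turn, with root bundles $M_i$. The isotropy group of a point $y'$ over $y$ is
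$$G_{y'}=\{(\gamma,t)\in G_y\times\mathrm U(1)^l:\ t_i^r=\chi_i(\gamma),\ \ t_i=1\text{ if }s_i(y)\ne0\}.$$
Since $G_y/K_y$ is abelian, Lemma 2.1.2 shows that
$$\varphi(\delta)=(\delta^r,\chi(\delta)) \tag{3.2.2}$$
defines a homomorphism $G_y\to G_{y'}$.

Its image meets $K_y\times\{1\}$ trivially. Indeed, $\chi(\delta)=1$ forces $\delta\in K_y$, and then $\delta^r=1$. We shall show that the subgroups $\varphi(G_y)$ are the kernels of a morphism to an orbispace with finite isotropy.

Take a chart $[U/\Gamma]$ of $F$ centered at $f$, in which the tautological lines are trivialized. Over it $F'=[U'/\Gamma']$, as in (3.1.1) but with $l$ root coordinates. Formula (3.2.2) defines a homomorphism $\varphi:\Gamma\to\Gamma'$. Its image is central, and it is open because $\varphi$ is surjective on Lie algebras. So $Q=\Gamma'/\varphi(\Gamma)$ is a finite group, and $\Gamma'\to Q$ defines a principal $Q$-bundle over the chart.

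We claim that for every $y'=(y,w)\in U'$, the kernel of $G_{y'}\to Q$ is $\varphi(G_y)$. It certainly contains $\varphi(G_y)$. Conversely, suppose that $\delta\in\Gamma$ and that $\varphi(\delta)$ fixes $y'$. Then $\chi_i(\delta)=1$ whenever $s_i(y)\neq0$. By (3.2.1), $\delta=\delta_0\kappa$ with $\delta_0\in G_y$ and $\kappa\in\ker(\Gamma\to T)=K_f$. Since $\varphi(\kappa)=1$, we get $\varphi(\delta)=\varphi(\delta_0)$. This proves the claim.

The subgroup $\varphi(G_y)$ does not depend on the chart. Cover $F'$ by finitely many such charts and apply Corollary 2.2.4. We obtain a morphism, with kernels $\varphi(G_y)$, from $F'$ to a compact orbispace with finite isotropy groups.

Pull back the faithful bundle of Theorem 2.1.1 along this morphism. The group $K_y\times\{1\}$ acts faithfully on the fibre of the result, and trivially on all the $M_i$. Applying Lemma 3.1.1 $l$ times gives $E$. $\Box$

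### 3.3 Descent from the flag bundle

Let $\mathrm{Fl}=\mathrm U(n)/T$, with its invariant probability measure, and let $A$ be its anticanonical line bundle. This bundle is homogeneous and positive. Let $\Pi_k$ be the orthogonal projection of $L^2(\mathrm{Fl};A^k)$ onto the holomorphic sections, and let $h_k$ be its rank.

We need two familiar facts from Toeplitz quantization (cf. [BMS]). For multiplication by a continuous function $f$,
$$\operatorname{tr}(\Pi_kf)=h_k\int f,\qquad\qquad \|[\Pi_k,f]\|\to0\quad\text{as }k\to\infty. \tag{3.3.1}$$
The convergence is uniform for $f$ in a compact subset of $C(\mathrm{Fl})$.

The first fact holds because the Bergman density is constant, by homogeneity. For the second, Hörmander's estimate gives $\|(1-\Pi_k)v\|\le Ck^{-1/2}\|\bar\partial v\|$. So $\|(1-\Pi_k)f\Pi_k\|=O(k^{-1/2})$ for smooth $f$. Apply this to $f$ and $\bar f$, and use uniform approximation.

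**Proposition 3.3.1:** *$X$ has a faithful vector bundle.*

**Proof:** Take a finite cover of $X$ by centered charts $[U_a/G_a]$, and a partition of unity $\rho_a$ with supports inside them. Over the support of $\rho_a$, the bundle $E$ of Proposition 3.2.1 is a $G_a$-bundle on a compact subset of $U_a\times\mathrm{Fl}$. It therefore has an equivariant isometric embedding $j_a$ into a product bundle whose fibre is a representation $R_a$ [Se]. Put $\nu=\sum\dim R_a$.

On the Hilbert space $L^2(\mathrm{Fl}(V_x);A^k\otimes E)$ define
$$\Theta_a=j_a^*(\Pi_k\otimes1)j_a,\qquad \Theta=\sum_a\rho_a(x)\,\Theta_a .$$
These operators are intrinsic and $G_x$-equivariant. We have $0\le\Theta\le1$, and $\Theta$ has rank at most $\nu h_k$.

As $x$ varies, the entries of $j_aj_b^*$ range over a compact subset of $C(\mathrm{Fl})$. So (3.3.1) gives, uniformly in $x$ and in operator norm,
$$\Theta_a\Theta_b=j_a^*\Pi_k(j_aj_b^*)\Pi_kj_b=j_a^*\Pi_kj_aj_b^*j_b+o(1)=\Theta_a+o(1).$$
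Hence $\|\Theta^2-\Theta\|\to0$ uniformly. Fix $k$ so large that the spectrum of $\Theta$ always lies in $[0,\epsilon]\cup[1-\epsilon,1]$, where $\epsilon<1/(2\nu)$. Let $\widehat E_x$ be the spectral subspace for $[1-\epsilon,1]$.

On the open set $\{\rho_c>0\}\subset U_c$, the operator $j_c\Theta j_c^*$ is a norm-continuous equivariant family on the fixed space $L^2(\mathrm{Fl};A^k)\otimes R_c$. Its spectral projections are then norm-continuous and of finite rank. So the spaces $\widehat E_x$ form a vector bundle of locally constant rank. Adding trivial summands, we make the rank constant.

The group $K_x$ acts trivially on $\mathrm{Fl}(V_x)$ and on $A$. Let $\sigma$ be an irreducible representation of $K_x$ occurring in $E|_{\mathrm{Fl}(V_x)}$, and let $E^\sigma$ be the isotypic subbundle. By (3.3.1), the trace of $\Theta$ on the $\sigma$-isotypic subspace is $h_k\operatorname{rank}E^\sigma\ge h_k$. So $\Theta$ has an eigenvalue at least $1/\nu>\epsilon$ there, and $\sigma$ occurs in $\widehat E_x$.

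It follows that $K_x$ acts faithfully on $\widehat E_x$. Therefore $V\oplus\widehat E$ is faithful. $\Box$

**Theorem 3.3.2:** *A compact Lie orbispace $X$ with an almost faithful vector bundle $V$ has a faithful vector bundle.*

**Proof:** Apply Corollary 2.2.4 to a finite cover by centered charts, regarded as principal bundles. The transition functions of $V$ lift the resulting morphism to $X\to B'$, and this lift is injective on isotropy groups. By Lemma 2.2.5 and Proposition 3.3.1, $B'$ has a faithful bundle. Its pull-back to $X$ is faithful. $\Box$

## 4 The Non-compact Case

### 4.1 Hulls of isotropy groups

Fix $n$ and $m$, and put $r=(m^2)!$. Given a representation $R$ of $\mathrm U(n)$ and a closed subgroup $H\subset \mathrm U(n)$, let $H^\sharp$ be the subgroup fixing $R^H$ pointwise. Let $S_H$ be the identity component of $H^\sharp$. The first lemma is a form of Jordan's theorem.

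**Lemma 4.1.1:** *There is a finite-dimensional representation $R\supset\mathbb C^n$ such that $[S_H,S_H]\subset H$ for every closed subgroup $H\subset\mathrm U(n)$.*

**Proof:** Choose representations $\mathbb C^n=R_1\subset R_2\subset\cdots$ such that every irreducible occurs in some $R_k$. Suppose that $H_k$ is a counterexample for $R_k$. Passing to a subsequence, the $H_k$ converge in the Hausdorff metric to a closed subgroup $C$. By the Montgomery–Zippin theorem [Br, II.5.6], after conjugating by elements tending to $1$ we may assume $H_k\subset C$.

The group $C$ is the stabilizer of a vector in some representation. So for large $k$ it is the pointwise stabilizer of $R_k^C$, and then $H_k^\sharp\subset C$. It suffices to show that $H_k\supset[C^0,C^0]$ for large $k$.

The Haar measures of the $H_k$ converge to that of $C$. Thus for large $k$, the groups $H_k$ and $C$ have the same invariants in $\operatorname{End}(\mathfrak c)$. In particular the orthogonal projection onto $\mathfrak h_k$ is $C$-invariant, so $\mathfrak h_k$ is a $C$-invariant ideal.

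Suppose that $\mathfrak h_k\not\supset[\mathfrak c,\mathfrak c]$ for infinitely many $k$. Along a subsequence, the sum $\mathfrak q\neq0$ of the simple ideals not contained in $\mathfrak h_k$ is constant. It is $C$-invariant and commutes with $\mathfrak h_k$, so $H_k$ has finite image in $\mathrm O(\mathfrak q)$.

By Jordan's theorem there is an integer $e\geq 1$, independent of $k$, such that any two $e$-th powers in this image commute. In the limit the same holds in the image of $C$. Every element of $C^0$ is an $e$-th power, so the image of $C^0$ is abelian. This contradicts $\mathfrak q\ne0$. $\Box$

Fix such an $R$, and put $H^+=S_HH$. Each $H^\sharp$ is the stabilizer of a vector in the fixed representation $R^{\oplus\dim R}$, which has finitely many orbit types. Since $H^+$ is open in $H^\sharp$, the groups $H^+$ fall into finitely many conjugacy classes. The quotient $A_H=S_H/(S_H\cap H)$ is a torus.

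Now let $\Gamma$ be a compact Lie group, and let $p:\Gamma\to\mathrm U(n)$ have image $H$ and kernel $K$ of order at most $m$. Let $\mathfrak a$ be the orthogonal complement of $\mathfrak h$ in $\mathfrak s=\operatorname{Lie}S_H$. Since $\mathfrak h\supset[\mathfrak s,\mathfrak s]$, it is central in $\mathfrak s$. It is also $H$-invariant, and it is identified with $\operatorname{Lie}A_H$.

The homomorphism
$$D=\mathfrak a\rtimes\Gamma\longrightarrow H^+,\qquad(\xi,\gamma)\mapsto\exp(\xi)\,p(\gamma)$$
is surjective and is an isomorphism on Lie algebras. Let $\Lambda$ be its kernel, a discrete group. For $(\xi,\gamma)\in\Lambda$, the element $p(\gamma)$ lies in $S_H$ and so acts trivially on $\mathfrak a$. Projection to $\mathfrak a$ therefore gives an exact sequence
$$1\to K\to\Lambda\to\pi_1(A_H)\to1. \tag{4.1.1}$$

By Lemma 2.1.2, the $r$-th powers form a subgroup $\Lambda^r$ of $\Lambda$. It is normal in $D$, and has index at most $mr^n$ in $\Lambda$. It meets $K$ trivially, because $\Lambda/K$ is torsion-free and $K^r=1$.

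**Definition 4.1.2:** *The hull of $(\Gamma,p)$ is the group $\Gamma^\dagger=D/\Lambda^r$, with the induced representation $p^\dagger:\Gamma^\dagger\to H^+\subset\mathrm U(n)$.*

The hull is a compact Lie group. It contains $\Gamma$, since $\Gamma\cap\Lambda=K$, and $p^\dagger$ extends $p$. The construction is natural under conjugation in $\mathrm U(n)$.

We call a closed subgroup $L\subset\Gamma$ *saturated* if every element of $\Gamma$ fixing $(\mathbb C^n)^L$ pointwise belongs to $L$.

**Lemma 4.1.3:**

1. *Up to isomorphism and conjugation in $\mathrm U(n)$, there are finitely many hulls.*
2. *For two hulls $(G,p)$ and $(G',p')$, the homomorphisms $\theta:G\to G'$ with $p'\theta$ conjugate to $p$ fall into finitely many $G'$-conjugacy classes.*
3. *If $L\subset\Gamma$ is saturated, the inclusion extends to an injective homomorphism $L^\dagger\to\Gamma^\dagger$ compatible with the representations.*

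**Proof:** (1) A hull is an extension of one of finitely many groups $H^+$ by a finite group $K'$ of order at most $mr^n$. There are finitely many outer actions of $\pi_0H^+$ on $K'$. For each, the extensions, if any exist, form a torsor under the finite group $H^2(BH^+;Z(K'))$.

(2) Pull back a bi-invariant metric from $\mathrm U(n)$ to $G$ and $G'$. Each $d\theta$ is then isometric, so these homomorphisms form a compact set by Arzelà–Ascoli. Sufficiently close homomorphisms between compact Lie groups are conjugate [CF, Lemma 38.1].

(3) A saturated subgroup contains $K$. Put $H_1=p(L)$, and use the subscript $1$ for the objects attached to $L$. Then $H_1^\sharp\subset H^\sharp$, so $\mathfrak a_1\subset\mathfrak s=\operatorname{Lie}D$. The formula
$$\iota(\xi,\gamma)=\exp_D(\xi)\,\gamma$$
defines a homomorphism $\iota:D_1\to D$ over $\mathrm U(n)$. It carries $\Lambda_1$ into $\Lambda$ and $\Lambda_1^r$ into $\Lambda^r$. So it induces a homomorphism $L^\dagger\to\Gamma^\dagger$, whose kernel lies in $\Lambda_1/\Lambda_1^r$.

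In terms of (4.1.1), $\iota$ is the identity on $K$, and on the quotients it is induced by the natural homomorphism of tori $A_{H_1}\to A_H$. Since $R\supset\mathbb C^n$, the group $S_{H_1}$ fixes $(\mathbb C^n)^L$ pointwise. Saturation then gives $S_{H_1}\cap H\subset H_1$. Thus $A_{H_1}\to A_H$ is injective, so $\pi_1(A_{H_1})\to\pi_1(A_H)$ is injective with torsion-free cokernel. In particular $\iota$ is injective on $\Lambda_1$.

Suppose that $\lambda\in\Lambda_1$ and $\iota(\lambda)=\mu^r$ with $\mu\in\Lambda$. Since the cokernel is torsion-free, $\mu=\iota(\lambda')\kappa$ for some $\lambda'\in\Lambda_1$ and $\kappa\in K$. By Lemma 2.1.2, $\mu^r=\iota(\lambda')^r$. Hence $\lambda=(\lambda')^r\in\Lambda_1^r$, and the kernel is trivial. $\Box$

### 4.2 Reduction to a compact model

**Proposition 4.2.1:** *For all $n$ and $m$ there is an integer $N$ with the following property. Let $X$ be a smooth Lie orbispace with a vector bundle $V$ of rank $n$. Suppose that for every $x$, $|K_x|\le m$ and $V_x$ contains the slice representation as a real subrepresentation. Then $X$ has a faithful bundle of rank $N$.*

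**Proof:** The space $X_{top}$ is metrizable, of covering dimension at most $d=2n$. Let $\mathcal T$ be a finite set of representatives for the hulls, as in Lemma 4.1.3(1).

Take a centered linear chart $[U/\Gamma]$. The stabilizer $L$ of any $u\in U$ is saturated, because $u$ is itself an $L$-fixed vector in the fibre of $V$ at the center. Extend the structure group of the principal bundle $U\to[U/\Gamma]$ from $\Gamma$ to $\Gamma^\dagger$.

Refine the cover by these charts to $d+1$ families of pairwise disjoint open sets. Within each family, merge the sets having the same hull. We obtain a cover $\{X_a\}$ indexed by $I=\{0,\dots,d\}\times\mathcal T$, and principal $G_a$-bundles $W_a\to X_a$, where $(G_a,p_a)$ is the hull labelled by $a$. These bundles are injective on isotropy groups, and $V|_{X_a}\cong W_a\times_{G_a}\mathbb C^n$.

Let $y\in X_a\cap X_b$, and form $G_y^\dagger$ using the representation $V_y$. By Lemma 4.1.3(3), the embeddings of $G_y$ in $G_a$ and $G_b$ extend to embeddings $\theta_a$ and $\theta_b$ of $G_y^\dagger$. These are compatible with the representations up to conjugation in $\mathrm U(n)$. So the image of $G_y$ in $G_a\times G_b$ lies in the graph
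$$(\theta_a,\theta_b)(G_y^\dagger).$$
By parts (1) and (2) of Lemma 4.1.3, up to conjugacy these graphs belong to a finite family $\mathcal H_{ab}$ which depends only on $n$ and $m$. We add the trivial group to this family, so that it is non-empty.

Lemma 2.2.1 now gives equivariant maps $W_a\times_XW_b\to Z_{ab}$, for a pattern which depends only on $n$ and $m$. Together with a partition of unity and the transition functions of $V$, they define a morphism $X\to B'$ which is injective on isotropy groups.

The compact orbispace $B'$ does not depend on $X$. By Lemma 2.2.5 and Proposition 3.3.1 it has a faithful bundle, of some rank $N$. Pull this bundle back to $X$. $\Box$

**Proof of Theorem A, parts 1 and 3:** The condition in part 3 is necessary by fact (b). For compact $X$ it is sufficient by Theorem 3.3.2.

Let $X$ be smooth and connected, and let $V$ be almost faithful of rank $n$. By fact (c) we may take $V$ smooth. Its frame bundle $P$ has finite isotropy groups, so it is an orbifold, of dimension $\dim X+n^2$.

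The tangent bundle of $P$ is $\mathrm U(n)$-equivariant, and so descends to a real vector bundle $V_1$ on $X$. At the center of a linear chart $[U/G_x]$, the fibre of $V_1$ is the direct sum of the slice representation and $\mathfrak u(n)/\mathfrak g_x$. Put
$$V'=V\oplus(V_1\otimes\mathbb C).$$

The kernel of $G_x$ on $V'_x$ acts trivially on $U$. It is therefore also the kernel at every point of a centered chart. Its order is thus constant on $X$, and is at most the order of any kernel $K_x$ of $V$. Apply Proposition 4.2.1 to $V'$, and then use facts (c) and (b). This proves part 3.

For an orbifold we may take $V=0$. Then $V'=TX\otimes\mathbb C$, whose kernel is the generic isotropy group. This proves part 1. $\Box$

## 5 Applications and Examples

### 5.1 Homotopy groups and the free loop space

In this subsection $X=[Y/G]$ is a connected orbifold, presented as in Theorem A with $G=\mathrm U(N)$.

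**Proof of Theorem A, part 2:** Let $E_j$ be the Stiefel manifold of $N$-frames in $\mathbb C^{N+j}$, which is $2j$-connected. The manifold $E_j\times_GY$ is an orbispace fibre bundle over $X$ with fibre $E_j$. By the exact homotopy sequence [C1, Theorem 4.2.5 and Example 4.2.6], the projection induces isomorphisms on $\pi_k$ for $k\le2j$. The natural map from $E_j\times_GY$ to the Borel space $EG\times_GY$ does so in the same range. Let $j\to\infty$. $\Box$

**Proof of Theorem B:** Since $G$ acts with finite stabilizers, there is a connection form on $Y$ for this action. Let $\mathcal P$ be the set of pairs $(\gamma,g)$, where $g\in G$ and $\gamma:\mathbb R\to Y$ is a smooth horizontal path with
$$\gamma(t+1)=g\cdot\gamma(t).$$
The group $G$ acts by $h(\gamma,g)=(h\gamma,hgh^{-1})$.

A smooth loop in $X$ is a principal $G$-bundle over $S^1$ with an equivariant map to $Y$, and the connection pulls back to this bundle. A point of the bundle over $0\in S^1$ determines a horizontal lift and its holonomy, that is, an element of $\mathcal P$. This identifies $\mathcal P$ with the set of isomorphism classes of loops equipped with such a point. In other words, $\mathcal P$ is the pull-back of $Y\to X$ under evaluation $\mathcal LX\to X$ at $0$.

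An automorphism of a loop preserves the connection, so it is trivial if it fixes the chosen point. Thus over a chart $(\mathcal O,G_\sigma)$ of the loop orbifold, $\mathcal P$ is the quotient of $\mathcal O\times G$ by a free action of the finite group $G_\sigma$. (For these charts see [C1, Theorem 3.5.5], and [C2, RV] in the non-effective case.) Hence $\mathcal P$ is a pre-Hilbert manifold and $\mathcal LX=[\mathcal P/G]$.

Translation of $t$ commutes with $G$ and covers the rotation of loops. Its fixed points are the pairs with $\gamma$ constant. They form the space $\{(y,g):gy=y\}$, whose quotient by $G$ is $\widetilde X$. $\Box$

### 5.2 Twisted vector bundles

**Proof of Theorem C:** The class $\alpha$ is the Bockstein of a class in $H^2_G(Y;\mu_m)$. The latter classifies a gerbe $X\to[Y/G]$ banded by $\mu_m$. Over a linear chart $[U/H]$, this gerbe is $[U/\widetilde H]$ for a central extension $\widetilde H$ of $H$ by $\mu_m$. So $X$ is a smooth Lie orbispace.

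A faithful representation of $G$ gives a bundle on $X$ with all kernels equal to $\mu_m$. By Theorem A, each component of $X$ has a faithful bundle, of rank bounded in terms of $G$, $\dim Y$ and $m$.

Split this bundle into weight subbundles for the central subgroup $\mu_m$. The weights which occur generate $\mathbb Z/m$. So some tensor product of at most $m$ of these subbundles has weight one, and this is an $\alpha$-twisted bundle. Taking multiples, we make the rank the same on all components. $\Box$

### 5.3 Examples

Connectedness is needed in part 1 of Theorem A, because no compact Lie group contains $(\mathbb Z/2)^k$ for all $k$. The next example shows that the hypothesis "compact or smooth" is needed in part 3.

**Example 5.3.1:** Form a graph of groups with vertices $v_1,v_2,\dots$ and groups $\Gamma_k=\mathbb Z/2^k\times\mathbb Z/2$. Join $v_k$ to $v_{k+1}$ by the embedding $(x,\varepsilon)\mapsto(2x,\varepsilon)$. Attach a loop at $v_k$ by the automorphism $(x,\varepsilon)\mapsto(x,\varepsilon+x\bmod2)$. The characters $\exp(2\pi ix/2^k)$ define a line bundle on the resulting one-dimensional orbispace, with all kernels of order two.

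A faithful bundle would have a non-zero subbundle on which $(0,1)$ acts by $-1$. Let $c_k(j)$ be the multiplicity in this subbundle of the character $j$ of $\mathbb Z/2^k$. The loops and edges give
$$c_k(j)=c_k(j+2^{k-1}),\qquad c_k(j)=c_{k+1}(j)+c_{k+1}(j+2^k).$$
By induction, each $c_k$ is a constant function. So the rank is divisible by $2^k$ for every $k$, which is impossible.

**Remark 5.3.2:** Theorem A gives no explicit value of $N$. It also leaves open Pardon's conjecture that the existence of enough vector bundles on a Lie orbispace is a purely cohomological question [Pa, §1]. Part 3 reduces the existence of a faithful bundle to that of an almost faithful one. A necessary condition for the latter is a class in $H^4(X;\mathbb Q)$ which restricts to a definite quadratic form on every $\mathfrak g_x$, namely $c_1(V)^2-2c_2(V)$. We do not know whether this condition is sufficient for compact $X$.

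Finally, Theorem C does not extend to all proper Lie groupoids. The following example uses a semidirect product of the kind considered in [LO, §5].

**Example 5.3.3:** The matrix $A=\begin{pmatrix}1&2\\2&5\end{pmatrix}$ is congruent to the identity modulo $2$. So it preserves both $\mathbb Z^2$ and $\mathbb Z^2+\mathbb Z(\tfrac12,0)$. Let $T$ and $\widetilde T$ be the tori with these character lattices. Then $\widetilde T\rtimes_A\mathbb Z$ is a central extension of $T\rtimes_A\mathbb Z$ by $\mu_2$.

Let $T\rtimes_A\mathbb Z$ act on $\mathbb R$ through translations by $\mathbb Z$. The action is proper with compact orbit space, and the extension defines a torsion $S^1$-gerbe over the action groupoid.

The weights of a non-zero twisted vector bundle would form a non-empty finite $A$-invariant subset of $(\tfrac12,0)+\mathbb Z^2$. No such set exists, since no eigenvalue of $A$ is a root of unity.

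## References

[AGV] D. Abramovich, T. Graber and A. Vistoli, *Gromov–Witten theory of Deligne–Mumford stacks*, Amer. J. Math. 130 (2008).

[ALR] A. Adem, J. Leida and Y. Ruan, *Orbifolds and Stringy Topology*, Cambridge University Press, 2007.

[BG] S. Bloch and D. Gieseker, *The positivity of the Chern classes of an ample vector bundle*, Invent. Math. 12 (1971).

[Bi] I. Biswas, *Parabolic bundles as orbifold bundles*, Duke Math. J. 88 (1997).

[BL1] E. Becerra and E. Lupercio, *Regular bundles on orbifolds: a short proof of presentability*, arXiv:2609.08125.

[BL2] E. Becerra and E. Lupercio, *Regular bundles on orbifolds II: ranks and obstructions*, arXiv:2610.02555.

[BMS] M. Bordemann, E. Meinrenken and M. Schlichenmaier, *Toeplitz quantization of Kähler manifolds and $gl(N)$, $N\to\infty$ limits*, Comm. Math. Phys. 165 (1994).

[Br] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

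[C1] W. Chen, *A homotopy theory of orbispaces*, arXiv preprint, 2001.

[C2] W. Chen, *On a notion of maps between orbifolds I. Function spaces*, Commun. Contemp. Math. 8 (2006).

[Ca] C. Cadman, *Using stacks to impose tangency conditions on curves*, Amer. J. Math. 129 (2007).

[CF] P. Conner and E. Floyd, *Differentiable Periodic Maps*, Springer, 1964.

[HM] A. Henriques and D. Metzler, *Presentations of noneffective orbifolds*, Trans. Amer. Math. Soc. 356 (2004).

[LO] W. Lück and B. Oliver, *The completion theorem in K-theory for proper actions of a discrete group*, Topology 40 (2001).

[Mi] J. Milnor, *Construction of universal bundles II*, Ann. of Math. 63 (1956).

[N] B. Noohi, *Homotopy types of topological stacks*, Adv. Math. 230 (2012).

[Pa] J. Pardon, *Enough vector bundles on orbispaces*, Compos. Math. 158 (2022).

[RV] D. M. Roberts and R. Vozzo, *Smooth loop stacks of differentiable stacks and gerbes*, Cah. Topol. Géom. Différ. Catég. 59 (2018).

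[Se] G. Segal, *Equivariant K-theory*, Publ. Math. IHÉS 34 (1968).

[TXL] J.-L. Tu, P. Xu and C. Laurent-Gengoux, *Twisted K-theory of differentiable stacks*, Ann. Sci. École Norm. Sup. 37 (2004).

[Zu] N. T. Zung, *Proper groupoids and momentum maps: linearization, affinity, and convexity*, Ann. Sci. École Norm. Sup. 39 (2006).
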